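\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\tA}{\tilde A}
\newcommand{\ta}{\tilde a_0}
\newcommand{\nn}{\mathfrak n}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bV}{\mathbf V}
\newcommand{\bx}{\mathbf x}
\newcommand{\sfe}{\mathsf e}
\newcommand{\sfh}{\mathsf h}
\newcommand{\sfr}{\mathsf r}
\allowdisplaybreaks

\title{Validity of Prandtl's Theory for Steady Navier--Stokes Flow\\ past a Finite Body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
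\maketitle

\begin{abstract}
We consider the stationary Navier--Stokes equations outside a fixed, compact, slender body of revolution in $\mathbb R^3$ with needle-like tips. The fluid adheres to the body and moves uniformly at infinity. For every small viscosity $\nu$ we construct a solution which, from the nose to the far wake, equals the potential flow plus a Prandtl layer up to a vanishing error. The flow stays attached through the pressure rise on the rear of the body. Its drag is of order $\sqrt\nu$, and is given in the slender limit by the formula of Blasius and Mangler. No inflow datum, force, suction or slip is used.
\end{abstract}

\section{Introduction}

Prandtl \cite{Prandtl} introduced the boundary layer in order to describe a body placed in a uniform stream. For a streamlined body, the theory predicts potential flow outside a thin layer and a thin wake, and a drag of order $\sqrt\nu$.

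The rigorous steady theory has dealt with one piece of this picture. The wall begins at an artificial inflow boundary, where a layer is prescribed, and it either ends at an artificial outflow boundary or never ends. The most complete result of this kind is that of Iyer and Masmoudi \cite{IM}. On a finite body three more things must happen. The layer must be created at the nose, it must survive a rise of pressure, and it must leave the body at the tail. The purpose of this paper is to justify the whole picture for a class of finite bodies.

\subsection{The Setting}

Let $(z,\rho)$ be cylindrical coordinates in $\mathbb R^3$, let $e$ be the axial unit vector, and put $a=\rho^2/2$. Given a compact body $K$, we study
\begin{equation}\label{NS}
\bu\cdot\nabla\bu+\nabla p^\nu=\nu\Delta\bu,\quad \operatorname{div}\bu=0\ \text{ in }\mathbb R^3\setminus K,\qquad \bu=0\text{ on }K,\qquad \bu-e\in L^6,\ \nabla\bu\in L^2 .
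\end{equation}
As in the classical design of airship hulls \cite{Karman}, we generate the body by doublets on its axis.

\begin{assumption}\label{ass}
The function $g\in C^\infty(\mathbb R)$ is positive on $(0,1)$ and zero elsewhere, first increases and then decreases, and satisfies $|g^{(j)}|\le C_jg(1+|\log g|)^{C_j}$ for all $j$.
\end{assumption}

An example is $g=e^{-1/(z(1-z))}$. For a fixed $\eps>0$, define
\begin{equation}\label{body}
\mu=\eps e^{-1/g},\qquad M=\int\frac{a\,\mu(z')\,dz'}{((z-z')^2+2a)^{3/2}},\qquad y=a-M,\qquad K=\overline{\{y<0\}}.
\end{equation}
Then $y$ is the stream function of the potential flow $\bV$ past $K$. We write $V=|\bV|$. The body is a spindle $\{\rho\le r(z)\}$ with $a_0:=r^2/2\approx\mu$. Away from its tips, its profile is essentially an arbitrary slender profile with one maximum.

\subsection{Asymptotics as $\nu\to0$}

Let $x$ be arclength from the nose along the streamline $\{y=0\}$, which consists of the wall and two half-axes. We extend $x$ as a constant along the equipotentials of $\bV$. Let $U(x)$ be the speed on $\{y=0\}$, and set
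\[
p=\tfrac12(1-U^2),\qquad s=y/U,\qquad A=a_0(x)+s .
\]
The tangential velocity $u=\psi_s$ should be governed by the Prandtl system with transverse curvature,
\begin{equation}\label{Pr}
uu_x-\psi_xu_s+p'=2\nu(Au_s)_s,\qquad u=0\text{ on the wall},\qquad u\to U\text{ as }s\to\infty,
\end{equation}
with $u=U$ upstream of the nose. This system contains Mangler's thin layer \cite{Mangler}, the logarithmic layer on a needle \cite{GL}, and the wake. In Section \ref{sec:layer} we solve it up to errors $O(\nu^\infty)$, and call the result $u^0$. The corrector $u^0-U$ is supported in $s\lesssim|\log\nu|^C(\sqrt\nu+\nu|x|)$.

\subsection{Main Theorem}

Let $f_B$ be the Blasius function, normalized by $2f_B'''+f_Bf_B''=0$, so that $f_B''(0)=0.332\dots$

\begin{theorem}\label{main}
Let $g$ satisfy Assumption \ref{ass}. For each sufficiently small $\eps>0$ there are $\nu_0,C>0$ such that, for every $0<\nu\le\nu_0$, problem \eqref{NS} has an axisymmetric solution $\bu^\nu$ with the following properties.
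\begin{itemize}
\item[(1)] At every point of the fluid with $\rho\ge\nu^2$,
\[
\big|\bu^\nu-\bV-(u^0-U)\bV/V\big|\le C\nu^{1/4}|\log\nu|^C .
\]
Moreover $\|\bu^\nu-\bV\|_{L^2(B\setminus K)}\le C_B\nu^{1/4}|\log\nu|^C$ for every ball $B$.
\item[(2)] In the region $\rho\ge\nu^2$, we have $\bu^\nu\cdot\bV>0$ in the fluid, and the wall shear is positive.
\item[(3)] The dissipation $F^\nu=\nu\int|\nabla\bu^\nu|^2$, which at unit speed is the drag, satisfies
\begin{equation}\label{drag}
\lim_{\eps\to0}\ \limsup_{\nu\to0}\ \Bigg|\frac{F^\nu}{4\pi f_B''(0)\big(\nu\int_0^1r^2dz\big)^{1/2}}-1\Bigg|=0 .
\end{equation}
In particular $C^{-1}\sqrt\nu\le F^\nu\le C\sqrt\nu$.
\end{itemize}
\end{theorem}

\begin{remark}[Scope]
The body does not depend on $\nu$. Some condition on the tail is needed, because Prandtl layers separate ahead of a rear stagnation point, but our tips are probably much thinner than necessary. We do not claim uniqueness, stability in time, or optimality of the rate $\nu^{1/4}$. The method does not cover the edges of a two-dimensional plate, which remain an open problem.
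\end{remark}

The theorem follows from a construction and a stability result.

\begin{theorem}[Construction of the Approximate Solution]\label{thm:approx}
There is $C_0$ such that, for every large $N$ and all small $\nu$, there is a bounded, solenoidal, axisymmetric field $\bar\bu$ which vanishes on $K$, has $\nabla\bar\bu\in L^2$, and satisfies
\begin{equation}\label{decay}
|\bar\bu-e|\le\nu^{-C_0}(1+|\bx|)^{-1/4}(1+\rho)^{-1}.
\end{equation}
Its Navier--Stokes residual, tested against a solenoidal $\bv\in C_c^\infty(\mathbb R^3\setminus K)$, is at most $\nu^N\|\nabla\bv\|_{L^2}$. It has the further properties listed in Proposition \ref{prop:bg}.
\end{theorem}

\begin{theorem}[Stability of the Approximate Solution]\label{thm:stab}
If $N$ is large and $\nu$ is small, then \eqref{NS} has a solution with $\|\nabla(\bu^\nu-\bar\bu)\|_{L^2}\le\nu^{N/2}$.
\end{theorem}

\subsection{Existing Literature}

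Leray \cite{Leray} proved that \eqref{NS} has solutions for every $\nu$; see \cite{Galdi}. His method does not describe them as $\nu\to0$. For the steady Prandtl equations, Oleinik's theory \cite{OS} gives global solutions under a favorable pressure gradient. Under an adverse gradient separation can occur \cite{DM}.

Steady Prandtl expansions were justified over a moving plate by Guo and Nguyen \cite{GN}, and over a short plate at rest by Guo and Iyer \cite{GI} and by G\'erard-Varet and Maekawa \cite{GM}. Gao and Zhang \cite{GZ} treated concave layers on longer intervals, and non-shear outer flows on short ones. Iyer and Masmoudi \cite{IM} reached $x=\infty$ for prescribed data near Blasius, and Gao and Xin \cite{GX} treated an infinite convergent channel. Guo, Li, Ma and Zhang \cite{GLMZ} recently handled axisymmetric flow in a short pipe. There are also results for closed streamlines along a moving wall, inside a disk \cite{FGLT} or outside it \cite{PZ}. We know of no earlier theorem in which steady no-slip flows past a fixed, solid, finite body converge to the potential flow.

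Our linear analysis builds on the quotient unknown of \cite{GI}, on the observation in \cite{IM} that concavity produces damping for this unknown, and on the decreasing weights of \cite{GZ,IM}. The von Mises and Crocco variables, and the lift of axisymmetric flows to $\mathbb R^5$, are classical.

\subsection{Main Ingredients}

\begin{itemize}
\item[(1)] \emph{Needle tips.} Near a planar edge there is a region where the full equations hold with no small parameter. A needle has no such region, because its friction, of order $1/|\log r|$, fades out gradually. Along a thin tail the pressure also falls again.
\item[(2)] \emph{A barrier that restores concavity.} A scale-invariant maximum principle for $u_{ss}/u_s^2$ carries the layer through the adverse gradient (Lemma \ref{lem:shape}).
\item[(3)] \emph{Damping with transverse curvature.} The linearization of \eqref{Pr} has a nonlocal term which is absent in the plane. It completes a square, see \eqref{square}. The estimates therefore lose only powers of $|\log\nu|$, although the radius passes through all scales.
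\item[(4)] \emph{A second multiplier.} On the nose, $r'/r$ is unbounded and has the wrong sign for the transverse velocity. Finite differences along streamlines show that this velocity is small (Lemma \ref{lem:second}).
\end{itemize}

\subsection{Notational Conventions}

We fix $\eps$ small, then $N$ large, and let $\nu\to0$. The letter $\La$ denotes quantities $C|\log\nu|^C$, where $C$ may depend on $\eps$, on $N$ and on the number of derivatives involved. A quantity is \emph{negligible}, written $\nn$, if it is $O(\nu^n)$ for every $n$. The cut-off $\chi$ is nonincreasing, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. We set
\begin{gather*}
R=x+5,\quad X=\nu^{-8N},\quad \delta=\sqrt\nu+\nu R,\quad a_1=e^{-\log^2\nu},\quad a_2=a_1^{1/4},\\
\ta=a_0+a_1,\quad \tA=A+a_1,\quad \psi_*=\sqrt{\nu\ta}+\nu R,\quad b=\min(\ta,\sqrt{\nu\ta}).
\end{gather*}
Thus $a_1$ is negligible while $|\log a_1|\le\La$. We call $\{s\le a_2\}$ the \emph{core}.

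Computations in $(x,s)$ take place in $-4\le x\le2X$, $s\le4R^2$. We write $f\in\mathsf mS$ if $|(R\p_x)^i(s\p_s)^jf|\le\La\mathsf m$ for all $i,j$. The class $S_*$ also allows powers of $1+|\log A|$, and coincides with $S$ on $\{s\ge a_1\}$. By interpolation, if $f\in S$ and $|f|\le\iota\le1$, then $f\in\iota^{1-\eta}S$ for every $\eta>0$.

\subsection{Plan of the Paper}

Section \ref{sec:eq} describes the geometry. Section \ref{sec:layer} treats the leading order layer, and Section \ref{sec:approx} proves Theorem \ref{thm:approx}. Section \ref{sec:lin} contains the linear estimates. Section \ref{sec:NL} proves Theorems \ref{thm:stab} and \ref{main}.

\section{Presentation of the Equations}\label{sec:eq}

\subsection{The potential flow}

Put $k=V^2/U^2$.

\begin{lemma}\label{lem:geo}
For small $\eps$ the following hold, with $c>0$ independent of $\eps$.
\begin{itemize}
\item[(1)] $K=\{0\le z\le1,\ a\le a_0\}$. As $\eps\to0$, $a_0=(1+o(1))\mu$ and $\bV=e+o(1)$ uniformly. The function $L=|\log a_0|$ satisfies $|L^{(j)}|\le C_jL(\log L)^{C_j}$.
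\item[(2)] $k-1$ and $a/A-1$ belong to $sR^{-2}S_*$. Also $p'\in R^{-4}S$ and $|p'|+|p''|\le\eps^{9/10}R^{-4}$.
\item[(3)] There is a point $x_1$ on the body such that $p'<0$ on $[x_1,\infty)$, and $a_0(x)\ge c\eps^{1/10}\max_{x'\le x}a_0(x')$ for $x\le x_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Away from the doublets, $M/a$ is $\eps$ times a smooth symbol of order $-3$. So we may assume that $z$ is bounded and $a\le1/2$. The kernel in \eqref{body} is even and has mass one, and $2aM_{aa}=-M_{zz}$. Hence, with all $z$-derivatives,
\[
M=\mu+O(\eps a|\log a|),\qquad M_a=h_0(z)-\tfrac12\mu''\log a+O(\eps a|\log a|).
\]
Here $h_0/\eps$ is a fixed smooth function, and $h_0=\int\mu(z')|z-z'|^{-3}dz'$ for $z\notin(0,1)$. Since $M/a$ decreases in $a$, $K$ has the stated form.

Assumption \ref{ass} gives $|\mu^{(j)}|\le C\mu|\log\mu|^C$. In the fluid $M\le a$, so the first formula gives $|\log a|\le2|\log\mu|$. Integrating the second then gives $M=\mu+O(a\eps|\log\eps|^C)$, and so $a_0=(1+o(1))\mu$.

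Write $f=O^*(\mathsf m)$ if every $\p_z^i(a\p_a)^jf$ is $O(\mathsf m|\log a|^C)$ in the fluid. Then $M_z=O^*(a)$ and $M_{aa}=O^*(1)$. If $\xi$ is the velocity potential, then $V^2=(1-M_a)^2+M_z^2/2a$ and
\[
V^2\p_\xi=(1-M_a)\p_z+M_z\p_a,\qquad V^2\p_y=(1-M_a)\p_a-(M_z/2a)\p_z .
\]
Therefore $\p_yV=O^*(1)$ and $\p_ya=1/V+O^*(a)$. Integration in $y$ gives the claims on $k$ and $a$. On the wall,
\[
U=1-h_0+O^*(\mu),\qquad a_0=\mu/(1-h_0)+O^*(\mu^2),
\]
and the rest of (1) and (2) follows.

Let $x_1$ be the last point where $\mu=\eps^{11/10}$. It approaches the tail as $\eps\to0$. Since $h_0'(1)\le-c\eps$, and $h_0'<0$ on $[1,\infty)$, we have $U'>0$ for $x\ge x_1$. The last claim holds because $\mu$ first increases and then decreases.
\end{proof}

\subsection{The stream function formulation}

All velocity fields below are axisymmetric without swirl. Define $\{f,g\}=f_sg_x-f_xg_s$ and
\[
\bar\p=\p_x-\frac{U'}Us\p_s,\qquad E'=-\bar\p^*\frac1{2a}\bar\p,\qquad E=\p_s^2+E',
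\]
where the adjoint is taken with respect to $dx\,ds$. Note that $Ey=0$. The volume element is $2\pi\,dx\,ds/k$. The field with stream function $\psi$ has components $\sqrt k\,\psi_s$ along $\bV$ and $-\sqrt k\,\bar\p\psi/\rho$ across it. Its vorticity is $\rho\zeta$ up to sign, where $\zeta=kE\psi$. The Navier--Stokes equations become
\begin{equation}\label{vort}
\mathcal N(\psi):=\{\psi,\zeta\}-\nu E(2a\zeta)=0 .
\end{equation}
If $\bv$ has stream function $\phi$, vanishes on $K$ and decays, then $\|\nabla\bv\|_{L^2}^2=4\pi\int ak(E\phi)^2$.

With $\Delta_5=\p_z^2+\p_\rho^2+3\rho^{-1}\p_\rho$, the Laplacian of $\mathbb R^5$, we have $\Delta_5(\psi/a)=2\zeta$. Equation \eqref{vort} then reads $\bu\cdot\nabla\zeta=\nu\Delta_5\zeta$.

\section{The Leading Order Layer}\label{sec:layer}

In this section $c$ and $C$ do not depend on $\eps$ or $\nu$.

\subsection{Von Mises formulation}

Very near the wall, solutions of \eqref{Pr} are multiples of $\log(A/a_0)$. We move the wall to $A=\ta$ and impose the Robin condition which this profile satisfies there. Exact no-slip is restored in Section \ref{sec:approx}. Set
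\[
\lambda=\log(\ta/a_0)\in(0,\infty],\qquad \gamma=2/\lambda+\sqrt{a_1},\qquad \beta=2\ta/\gamma .
\]
Then $a_1/2\le\beta\le4\sqrt{a_1}$. Lemma \ref{lem:geo}(1), used separately for $a_0\ge a_1^2$ and $a_0\le a_1^2$, gives $\ta\in\ta S$ and $\gamma\in\gamma S$.

We take $(x,\psi)\in[-2,2X]\times[0,X^2]$ as variables, so that $s=\int_0^\psi d\psi/u$. In this section $\zeta=u_s=uu_\psi$, $T=2\tA\zeta$ and $m=\nu T_s$. The problem is
\begin{equation}\label{vM}
u_x+p'/u=\nu T_\psi,\qquad T=\gamma u\ \text{ at }\psi=0,\qquad \zeta=0\ \text{ at }\psi=X^2 .
\end{equation}
For $\Phi=u^2/2+p$ it reads
\begin{equation}\label{Phi}
\Phi_x-2\nu\Phi_\psi=2\nu\tA u\,\Phi_{\psi\psi}=:\Gamma,\qquad\text{and}\qquad m=uu_x+p'=\Gamma+2\nu\zeta .
\end{equation}
At $x=-2$ we take $u(X^2)=U$ and $\zeta=\zeta_0a_1(a_1+\psi)^{-1}(1-\psi/X^2)$, where $\zeta_0$ is fixed by the Robin condition. Then $U-u\le\La\sqrt{a_1}$ initially.

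The problem is uniformly parabolic while $u>0$. It has a classical solution, which is smooth for $x>-2$ and continues as long as $\min u$ stays positive. By the maximum principle, $u\le U$ and $\zeta>0$ for $\psi<X^2$.

\subsection{Absence of separation}

Let $x_0$ be the first point where $a_0=\nu$. Define
\[
P=\zeta_s/\zeta^2,\qquad G=2\nu\tA\zeta^2,\qquad \hat\psi=C_*\Big(\nu R+\Big(\nu\int_{-2}^x\ta\Big)^{1/2}\Big),\qquad \alpha=\alpha_0e^{-x},
\]
where $C_*$ is a large and $\alpha_0$ a small absolute constant. Note that $\Gamma=GP$. Let $h=0$ for $x\le x_0$, and $h=\eps^{-1/5}\max(p',0)$ for $x>x_0$. Away from $x_0$ we have $h+|h'|\le\eps^{7/10}$.

\begin{lemma}\label{lem:shape}
The solution exists up to $x=2X$. It satisfies $P\le F:=h\chi(4u)-\alpha u^3$ for $x\le x_1$, and $P\le0$ for $x\ge x_1$. Moreover
\begin{equation}\label{thick}
s\zeta\le Cu,\qquad U^2-u^2\le Ce^{-\psi/\hat\psi}+Ca_1^{1/3},\qquad \zeta\ge c/\hat\psi\ \text{ where }u\le\tfrac12 .
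\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Consequences of $P\le1$.} Since $P=\p_u\log\zeta$, we have $\zeta(\psi')\le9\zeta(\psi)$ for $\psi'\ge\psi$. Hence $s\zeta\le Cu$ and $\tA u\le C(\ta+\psi)$. On $\psi\ge\hat\psi$ the function
\begin{equation}\label{expbar}
e^{1-\psi/\hat\psi}+a_1^{1/3}\big(1+(\psi+2\nu x)/X^2\big)
\end{equation}
is therefore a supersolution of \eqref{Phi}, and it increases at $\psi=X^2$. So it dominates $\frac12-\Phi$. Thus $u\ge0.9$ at $\psi=C\hat\psi$, and \eqref{thick} follows. In particular $u(x,0)=\beta\zeta(x,0)\ge a_1^2$, and the solution continues. By Lemma \ref{lem:geo}(3), where $u\le\frac12$ we have
\begin{equation}\label{Glow}
\nu\zeta\ge c\quad(x\le x_0),\qquad G\ge c\eps^{1/10}\quad(x_0\le x\le x_1).
\end{equation}

\emph{Step 2: No interior contact.} Initially $P\le-a_1^{-1/2}$. By Hopf's lemma, $P\to-\infty$ as $\psi\to X^2$. Suppose that $P$ touches $F$ for a first time $x\le x_1$. In Crocco's variables $(x,u)$ we have $\tA_u=1/\zeta$, and
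\[
P_x=\p_u\Big[\frac{G(P_u+P^2)+(2\nu\zeta+p')P}u\Big],\qquad G_u=2GP+2\nu\zeta .
\]
At an interior contact, this gives $F_x\le GI_1+2\nu\zeta I_2+p'I_3$, where
\[
I_1=\Big(\frac{F_u}u\Big)_u+\frac{4FF_u}u-\frac{F^2}{u^2}(1-2uF),\qquad I_2=\frac{2(F_u+F^2)}u-\frac F{u^2},\qquad I_3=\Big(\frac Fu\Big)_u .
\]
Since $h\ll\alpha\ll1$, we find $I_1\le-2\alpha$, $I_2\le-4\alpha u$ and $I_3\le0$. If $p'<0$, then $h=0$ and $I_3=-2\alpha u$. Hence
\[
h'\chi(4u)+\alpha u^3\le-2\alpha G-8\nu\zeta\alpha u+2|p'|\alpha u .
\]
This is false for $u\ge\frac12$ because $p'$ is small. It is false for $u\le\frac12$ by \eqref{Glow}.

\emph{Step 3: No contact at the wall.} Differentiating $u=\beta\zeta$ along the wall gives $m-um_u=p'+u^2\beta'/\beta$, that is,
\begin{equation}\label{wallP}
G(P-uP_u-2uP^2)+2\nu\zeta(1-2uP)=p'+u^2\beta'/\beta .
\end{equation}
At a contact, $P=F$ and $P_u\le F_u$. Also $\La u^2\le\frac12\nu u/\beta=\frac12\nu\zeta$. So \eqref{wallP} gives $Gh\chi(4u)+\nu\zeta\le2p'$. This is false for $u\ge\frac14$, since $\zeta=u/\beta$ is then huge. It is false for $u\le\frac14$ by \eqref{Glow} and the choice of $h$.

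Finally, $h(x_1)=0$. For $x\ge x_1$, compare $P$ with $\iota e^{C_\nu x}$ and let $\iota\to0$. A large $C_\nu$ excludes interior contact, and \eqref{wallP} with $p'<0$ excludes contact at the wall.
\end{proof}

\begin{lemma}\label{lem:bar}
We have $u\ge\La^{-1}s/(s+b)$ and $\zeta\le\La/(s+b)$. For $x\le0$, $U-u$ is negligible.
\end{lemma}

\begin{proof}
Let $v(x,s)\ge0$ be increasing and concave in $s$, and regard it as a function of $\psi=\int_0^sv$. Suppose that $u\ge v$ up to a first interior contact. There the value of $s$ for $u$ is at most that for $v$, and $(v^2)_{\psi\psi}\le0$. Hence
\begin{equation}\label{comp}
vv_x+p'\ge2\nu(\tA v_s)_s ,
\end{equation}
with $v_x$ taken at fixed $\psi$. For an upper barrier the inequality is reversed. The first three barriers below satisfy $|v_x|\le\La v$. We let $\iota$ be a small negative power of $|\log\nu|$, chosen after this $\La$.

For $x_0\le x\le x_1$, the lower bound follows from \eqref{thick}.

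For $x\le x_0$, take $v=\iota\log(1+s/\ta)+c_1s/\nu$ on $s\le\sqrt\iota\,\nu$, where $c_1$ is a small absolute constant. The right side of \eqref{comp} equals $2c_1$, so \eqref{comp} fails. At the upper end, $v\le2c_1\sqrt\iota$, and \eqref{thick} gives $u^2\ge c\psi/\nu\ge c\sqrt\iota\,v/2>v^2$.

For $x\ge x_1$, take $v=\iota\log(1+s/b)$. The right side of \eqref{comp} is at least $-2\iota$, while $p'$ is negative and bounded away from zero on $[x_1,2]$. For $x\ge2$, both $v_x$ and the right side vanish. So \eqref{comp} fails again, and the lower bound is proved.

As an upper barrier take $v=4t-t^2$, where $t=(s+2\beta)/(\iota b)\le1$. It satisfies $2\nu(\tA v_s)_s\le-\iota^{-2}$, and $v>\beta v_s$ at the wall. Thus $u(x,0)\le8\beta/(\iota b)$, which means $\zeta(x,0)\le\La/b$. Step 1 above gives the bound for all $s$.

For $x\le0$, use the lower barrier $v=U-a_1^{1/4}e^x\log(10X^2/(s+a_1))$. It has $(\tA v_s)_s=0$ and $vv_x+p'<0$, and $2a_1v_s>\gamma v$ at the wall.
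\end{proof}

\subsection{The damping identity}

We write a variation of $u$ at fixed $\psi$ as $uw$, and put $q=\int_0^sw\,ds$ and $\tilde w=w-q/\tA$. The linearization of \eqref{vM} is
\begin{equation}\label{lin}
(uw)_x-p'w/u-\nu\dot T_\psi=f/u,\qquad \dot T=2\tA uw_s+2Tw-Tq/\tA,\qquad \dot T=Tw\ \text{ at }\psi=0 .
\end{equation}
Since $(q/\tA)_s=\tilde w/\tA$, we have the pointwise identity
\begin{equation}\label{square}
\dot Tw_s=2\tA uw_s^2+T\tilde w^2/\tA+\tfrac12T(w^2+\tilde w^2)_s .
\end{equation}
Let $\mathcal H=\int u^2w^2ds$ and $\mathcal D=2\nu\int\tA uw_s^2ds$. Multiply \eqref{lin} by $w$ and integrate over $0\le\psi\le\psi_1$. The wall terms cancel, and we obtain
\begin{gather}\label{energy}
\tfrac12\mathcal H'+\mathcal D+\int\Pi\,ds+\nu\big[\tfrac12T(w^2+\tilde w^2)-\dot Tw\big]_{\psi=\psi_1}=\int fw\,ds,\\
\Pi:=(\nu\zeta-\tfrac12\Gamma)\tilde w^2-\tfrac32p'w^2 .\notag
\end{gather}
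By Lemma \ref{lem:shape}, $\Pi\ge0$ for $x\ge x_1$, and $\Gamma\le0$ for $x\le x_0$.

\begin{lemma}\label{lem:pos}
Let $x\le x_1$ and $u(x,\psi_1)\ge0.9$. Then $\int(\frac12\Gamma\tilde w^2+\frac32p'w^2)\,ds\le\eps^{1/2}(\mathcal D+\mathcal H)$.
\end{lemma}

\begin{proof}
By \eqref{thick} and \eqref{Glow}, $s^2\le C\eps^{-1/10}\nu\tA u$ where $u\le\frac12$. Hardy's inequality for $\chi(4u)w$ gives
\begin{equation}\label{P2}
\int w^2\le C\int_{u\le1/2}s^2w_s^2+C\int_{u\ge1/4}w^2\le C\eps^{-1/10}(\mathcal D+\mathcal H).
\end{equation}
This controls the pressure term.

Now let $x\ge x_0$. Put $\eta=2\eps^{7/10}$, $\chi_1=\chi(4u-1)$ and $J=\eta u\chi_1$. We have $(\nu TJ)_s\ge GJ'+\Gamma J$. Integration by parts and Young's inequality give
\[
\int\big(GJ'+\Gamma J-\tfrac12\eta\chi_1G\big)\tilde w^2\le C\eta\nu\int\tA u\tilde w_s^2 .
\]
The bracket is at least $\Gamma=GP$. Indeed $P\le\eta/2$ for $u\le\frac12$, and $P\le-\alpha/8$ for $u\ge\frac12$. Finally $\tilde w_s=w_s-\tilde w/\tA$ and $\tA\ge\nu/2$. So the right side is at most $C\eta(\mathcal D+\int w^2)$, and we use \eqref{P2} again.
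\end{proof}

\subsection{Conormal regularity}

\begin{proposition}\label{prop:reg}
For $x\ge-1$ and $\psi\le X^2/4$, we have $u\in uS$, $\zeta\in(s+b)^{-1}S$ and $m\in R^{-1}S$.
\end{proposition}

\begin{proof}
\emph{Step 1: The region $\psi\ge\psi_*$.} With $t=\log\psi$, equation \eqref{Phi} reads
\[
\Phi_x=2\nu\tA u\psi^{-2}\big(\Phi_{tt}-\Phi_t+\psi\Phi_t/(\tA u)\big),\qquad \tA_t=\psi/u .
\]
The logarithms of $u$ and $\tA$ have bounded $t$-derivatives. On $|t-t_0|\le1$, use $\int(2\nu\tA u\psi^{-2})|_{t_0}\,dx$ as time. The equation is then uniformly parabolic, with absolute constants.

Going backward, either we reach the initial datum, or we remain in $\psi\ge\psi_*/10$ for a time $\La^{-1}$. This is because $|R\p_x\log\psi_*|\le\La$. In that region $u\ge\La^{-1}$. We use the Schauder estimates for coefficients that are H\"older in space only \cite{Brandt}. They bound the spatial $C^{2,1/2}$ norm of a solution by its supremum and the spatial $C^{1/2}$ norm of the forcing. Applied repeatedly at scale $\La^{-1}$, they give $|\p_t^ju|\le\La$ for all $j$.

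By the equation, $(R\p_x)^i\p_t^ju$ is then bounded by a polynomial in the quantities $\tA^{-1}(R\p_x)^l\tA$. The total order of each monomial is at most $i-1$.

\emph{Step 2: The wall cell.} Work on an $x$-interval of length $R/\La$, freeze $R$ and $\psi_*$ there, and let $\psi_1$ be a large fixed multiple of $\psi_*$, depending on $\eps$. Set $\sfh(w)=\mathcal H/\psi_*$ and $\sfe(w)=(R\mathcal D+\mathcal H)/\psi_*$. Lemma \ref{lem:bar} and $u\ge a_1^2$ give $\int ds/(\nu\tA u)\le\La R/\psi_*$ on the cell. Therefore
\begin{equation}\label{cell}
\sup|w|+\int|w_s|\,ds\le\La\sqrt{\sfe(w)},\qquad \nu T\le\La\psi_*/R .
\end{equation}
Let $w_j=R^j\p_x^ju/u$, with energies $\sfh_j$ and $\sfe_j$. Let $\sfr_j$ be the sum of all products $\prod\sqrt{\sfe_i}$, the empty one included, whose indices satisfy $1\le i<j$ and add up to at most $j$.

The function $w_j$ solves \eqref{lin} with three extra terms: a source, a wall datum and a flux. Each involves such a product of the $w_i$ or of their averages, times $\La/R$ for the source and $\La T$ for the other two. In the flux, one factor $Tw_i$ may be replaced by $\tA u\p_sw_i$. By Step 1, $|w_j|+|\psi\p_\psi w_j|\le\La\sfr_j$ at $\psi_1$. Hence \eqref{energy}, Lemma \ref{lem:pos} and \eqref{cell} give
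\begin{equation}\label{E1}
R\sfh_j'+\sfe_j\le\La(\sfh_j+\sfr_j^2).
\end{equation}
Next, test the equation for $w_{j-1}$ against $w_j$, and differentiate $\sfh_j$ directly. This gives
\begin{equation}\label{E2}
\sfh_j\le\La(\sqrt{\sfe_{j-1}}+\sfr_{j-1})\sqrt{\sfe_j},\qquad R|\sfh_j'|\le2\sqrt{\sfh_j\sfh_{j+1}}+\La\sqrt{\sfe_1}\,\sfh_j .
\end{equation}

Suppose that $\sfh_i\le\La$ for $i<j$ and $\sfe_i\le\La$ for $i<j-1$. This is true for $j=1$, since $w_0=1$. Then \eqref{E1} and \eqref{E2} give $\sfe_{j-1}\le\La(1+\sqrt{\sfh_j})$. It follows that $\sfr_j^2\le\La(1+\sfh_j)$ and $\sfh_j^{3/2}\le\La(1+\sfe_j)$. So
\[
R\sfh_j'+\La^{-1}\sfh_j^{3/2}\le\La(1+\sfh_j).
\]
Whatever its initial value, $\sfh_j\le\La$ on the later half of the interval. By induction and \eqref{cell}, $|w_j|\le\La$ on the cell for every $j$. By Step 1 and induction on $j$, the same holds everywhere.

\emph{Step 3: Normal derivatives.} The relations $T(x,0)=\gamma u$ and $\nu T_s=uu_x+p'$ give $\nu|(R\p_x)^jT|\le\La\psi_*/R$ on the cell. Repeated use of these relations and of $u_s=T/2\tA$ bounds all $\psi\p_\psi$ derivatives. The fields $R\p_x|_s$ and $s\p_s$ are combinations of $R\p_x|_\psi$ and $\psi\p_\psi$. Their coefficients, $Rus_x/\psi$ and $us/\psi$, obey the same bounds.
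\end{proof}

Define the weight $\omega=\nu^{1/4}(s+\psi_*)^{-1/2}$. We call a set $\{x\ge-\frac12,\ s\le\La\delta\}$ a \emph{layer}.

\begin{proposition}\label{prop:linlayer}
Let $f\in\omega R^{-1}S$ be supported in a layer. Let $w$ solve \eqref{lin}, with $w=0$ for $x\le-\frac12$ and at $\psi=X^2/4$. Then $w\in\omega S$ and $(uq)_{ss}\in\omega(s+b)^{-1}S$. Outside a layer, $w$ is negligible.
\end{proposition}

\begin{proof}
We have $\|f\|_{L^2_s}\le\La\nu^{1/4}/R$, and $\int w^2\le\La(R\mathcal D+\mathcal H)$ by \eqref{cell}. So \eqref{energy} and Lemma \ref{lem:pos} give $\mathcal H\le\La\sqrt\nu$ for all $x$. Thus $w$ has root mean square at most $\La\omega$ on each dyadic band in $\psi\ge\psi_*$, and $\sfh(w)\le\La\omega^2$ on the wall cell.

Let $B=1+\sup|w|/\omega$. The function $u^2w$ solves the linear equation in \eqref{Phi} with source $\Gamma\tilde w+f$. A barrier of the form \eqref{expbar} shows that $|w|\le\nn B$ outside a layer. The three steps above apply to \eqref{lin}, whose coefficients are now under control, with $w_j=R^j\p_x^j(uw)/u$. They give the claimed bounds with an extra factor $B$.

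In $\psi\ge\psi_*$, interpolation with the mean square bound gives $|w|+|\psi w_\psi|\le\La\sqrt B\,\omega$. On the wall cell, \eqref{E1} and \eqref{E2} with $j=0$ then give $\sfe(w)\le\La B\omega^2$. Hence $B\le\La\sqrt B$, and so $B\le\La$.
\end{proof}

\section{The Approximate Solution}\label{sec:approx}

From now on $\p_x$ is taken at fixed $s$. Let $\mathcal B$ be the class of functions $\Psi$ such that $\Psi(x,0)=0$, $\Psi_s$ is supported in a layer, and
\[
\Psi_s\in S,\qquad \Psi_{ss}\in(s+b)^{-1}S,\qquad \nu(\tA\Psi_{ss})_s\in R^{-1}S .
\]
After cutting off negligible tails, the solution of \eqref{vM} becomes $u^0=U+\Psi^0_s$ with $\Psi^0\in\mathcal B$. We extend $u^0$ by $U$ to the rest of the fluid, and write $m^0$ and $\Gamma^0$ for the associated quantities.

\subsection{The outer flow}

Let $\mathcal K\Psi$ be the finite energy solution of $E\psi=\chi(x/X)\Psi_{ss}$ which vanishes at $s=0$. We write $\mathcal K\Psi=\chi(x/X)\chi(s/R^2)\Psi+\phi'$.

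\begin{lemma}\label{lem:outer}
If $\Psi\in R^{-\eta}\mathcal B$ with $0\le\eta\le\frac12$, then $\phi'\in\sqrt\nu R^{-1-\eta}sS$. The velocity of $\phi'$ is at most $\La\sqrt\nu(1+|\bx|)^{-1-\eta}$ everywhere.
\end{lemma}

\begin{proof}
We have $E\phi'\in R^{-2-\eta}A^{-1}\min(s,\delta)S_*$, with support in $s\le2R^2$. Split this source into dyadic pieces $R\sim R_1$. There are at most $\La$ of them. For a test function, $|\theta|\le\sqrt s\,\|\theta_s\|_{L^2_s}$. Hence each piece generates a velocity with $L^2$ norm at most $\La\sqrt\nu R_1^{1/2-\eta}$. This is the claimed bound in the mean, at all scales $|\bx|\gtrsim R_1$. At smaller scales, apply the maximum principle to the harmonic function $\phi'/a$ in $\mathbb R^5$.

It remains to pass to pointwise bounds on a block, rescaled to unit size. We apply Caccioppoli's inequality successively to $\phi_j=\p_x^j\phi'$, first replacing $a$ by $a+\iota$ and then letting $\iota\to0$. The logarithms in the commutators are absorbed by Hardy's inequality, which gives, for any $\sigma>0$,
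\[
\int|\log A|^C\phi_j^2/A\le\sigma\int(\p_s\phi_j)^2+C_\sigma\int\phi_j^2/A .
\]
So every $\p_s\phi_j$ is bounded in $L^2$, and hence $\phi_j=O(\sqrt s)$. The equation now bounds $\p_s^2\phi_j$ in $L^1_s$, so $\p_s\phi_j$ is bounded. The $s\p_s$ derivatives also follow from the equation.
\end{proof}

\subsection{Iteration}

For $\Psi\in\mathcal B$, let $f_{\mathrm P}(\Psi)$ be the residual of $y+\Psi$ in \eqref{Pr}, with $\tA$ in place of $A$. Define
\[
f'=-\nu\p_s\big(2(ak-A)\Psi_{ss}\big)-\int_s^\infty\Big(\{\phi',k\Psi_{ss}\}+\{y+\Psi,(k-1)\Psi_{ss}\}-\nu E'(2ak\Psi_{ss})\Big).
\]
For $x\le X$ we have
\begin{equation}\label{split}
\mathcal N(y+\mathcal K\Psi)=\p_s\big(f_{\mathrm P}+f'+2\nu a_1\Psi_{sss}\big).
\end{equation}
The term $f'$ is at most bilinear in $\Psi$. By Lemmas \ref{lem:geo} and \ref{lem:outer}, $f'\in\sqrt\nu R^{-2}S$ on $s\ge a_1$. We measure the errors by
\[
f=f_{\mathrm P}+(1-\chi(s/a_1))f',\qquad \big(2\ta\Psi_{ss}-\gamma(U+\Psi_s+\phi'_s)\big)\big|_{s=0}=\gamma\,\mathfrak j+\nn ,
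\]
and say that $\Psi$ has \emph{accuracy} $\tau$ if $f\in\tau\omega R^{-1}S$ and $\mathfrak j\in\tau R^{-1}S$. In a layer, $\La^{-1}R^{-1/2}\le\omega\le\nu^{-1/4}R^{-1/2}$. Therefore $\Psi^0$ has accuracy $\sqrt\nu$.

Suppose that $\Psi$ has accuracy $\tau\le\sqrt\nu$, and that
\begin{equation}\label{close}
\Psi-\Psi^0\in\nu^{1/4}R^{-1/2}\mathcal B .
\end{equation}
First add $-(\mathfrak j/U)\Psi^0$. Since $2\ta\Psi^0_{ss}-\gamma\Psi^0_s=\gamma U+\nn$ at the wall, this removes $\mathfrak j$, up to the change in $\phi'$. It keeps $f$ in its class.

Next solve \eqref{lin} with source $-f$, and add $\dot\Psi=u^0q$, with its negligible tail cut off. This function solves the linearized Prandtl equation at fixed $s$, together with the Robin condition. By Proposition \ref{prop:linlayer} and that equation, $\dot\Psi_s\in\tau\omega S$ and $\dot\Psi\in\tau\nu^{-1/4}R^{-1/2}\mathcal B$.

The new errors are of two kinds. The changes in $f'$ and $\phi'$ gain a factor $\sqrt\nu\,\nu^{-1/4}$. The products of $\dot\Psi$ with itself or with $\Psi-\Psi^0$ gain a factor $\nu^{1/4}$. So the accuracy becomes $\nu^{1/4}\tau$, and \eqref{close} persists. After finitely many steps, $\tau\le1/X$.

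\begin{lemma}\label{lem:wake}
The resulting $\Psi$ belongs to $\nu^{-C}R^{-3/4}\mathcal B$, with $C$ independent of $N$.
\end{lemma}

\begin{proof}
Integrating \eqref{vM} gives
\begin{equation}\label{mom}
\frac d{dx}\int(U-u^0)\,d\psi=\nu T(x,0)+p'\int\Big(\frac1{u^0}-\frac1U\Big)d\psi+\nn .
\end{equation}
For $x\ge2$ the right side is at most $\nn$, so $\|\Psi^0_s\|_{L^1_s}\le\La\sqrt\nu$. Also $|\Psi^0_{ss}|\le\La/(\nu R)+\nn/\tA$ there. Hence $|\Psi^0_s|\le\nu^{-C}R^{-1/2}$. Interpolation and \eqref{close} then show that
\[
\Psi_{sx}-2\nu(\tA\Psi_{ss})_s=O(\nu^{-C}R^{-15/8}),
\]
with support in $s\le\La R$ and with negligible flux at $s=0$. This is the planar heat equation outside a disk. Its Neumann kernel is bounded by $C/(\nu x)$, so Duhamel's formula gives $|\Psi_s|\le\nu^{-C}R^{-7/8}$. A second interpolation, together with the equation, finishes the proof.
\end{proof}

\subsection{Restoring the no-slip condition}

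Let $\psi^\sharp=y+\mathcal K\Psi-\chi(x/X)\chi(s/\delta)(\mathfrak j/U)\Psi^0$ and $u_w=\psi^\sharp_s(x,0)$. Denote by $T^\sharp$ the stress $2\tA(\psi^\sharp-\phi')_{ss}$. Then $T^\sharp(x,0)=2u_w/\lambda+\nn$. We define $\bar\bu$ by the stream function
\[
\bar\psi=\psi^\sharp+\frac{u_w}\lambda\,\chi\Big(\frac s{\sqrt{a_1}}\Big)\int_0^s\log\frac A\tA\,ds,
\]
and put $\bar u=\bar\psi_s$ and $\bar m=2\nu(A\bar u_s)_s$. On the body, $\bar u(x,0)=0$ exactly.

\begin{proposition}\label{prop:bg}
The vorticity of $\bar\bu$ is supported in a layer, within $x\le2X$. For $x\le X$ and $s\le R^2$:
\begin{itemize}
\item[(1)] $\bar u-u^0\in(\nu^{1/4}u^0+\nn)S$ on $s\ge2\sqrt{a_1}$;
\item[(2)] $\bar u_s-u^0_s\in\nu^{1/4}(s+b)^{-1}S$ and $\bar m-m^0\in\nu^{1/4}R^{-1}S$ on $s\ge a_2$;
\item[(3)] in the core, $\bar u\in S_*$, and
\[
|\bar u_s|+s|\bar u_{ss}|\le\frac\La{(1+\lambda)A}+\frac\La{s+b}+\La|\log s|^C,\qquad (\bar u_s)_-+|\bar m|+s|\bar m_s|\le\frac\nn{s+\sqrt{a_1s}} .
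\]
\end{itemize}
\end{proposition}

\begin{proof}
The equation for $\phi'$ gives $\phi'_{ss}\in\sqrt\nu(s+b)^{-1}S_*\cap R^{-2}S_*$. Together with \eqref{close}, this proves (2). It also proves (1) where $b\le\sqrt{a_1}$, since then $u^0\ge\La^{-1}$. Where $b\ge\sqrt{a_1}$, the Robin condition makes both wall values negligible. There we integrate the bound on $\psi^\sharp_{ss}-u^0_s$ from the wall.

Next we check that $u_w>0$. If $u^0(x,0)\ge\frac12u^0(x,b)\ge\La^{-1}$, this follows from \eqref{close}. Otherwise $u^0_s(x,0)\ge1/(\La b)$, so $T^\sharp(x,0)\ge\La^{-1}$, and again $u_w>0$.

In the core, $T^\sharp=2u_w/\lambda+\nn+O(\La s/\nu)$, and
\[
2A\bar u_s=T^\sharp+\frac{a_1}\tA\Big(\frac{2u_w}\lambda-T^\sharp\Big)=\frac{2u_w}\lambda+\frac A\tA\Big(T^\sharp-\frac{2u_w}\lambda\Big)
\]
modulo $\nu^{-C}AS_*$. The omitted terms come from $\phi'$ and from the cut-off. This gives the second bound in (3), and more precisely $|\bar m|\le\nu^{-C}|\log s|^C+\nn/\tA$. The other claims in (3) are read off from the definition of $\bar\psi$, using $\lambda^{-1}\log(A/\tA)\in S_*$.
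\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
The field $\bar\bu$ is bounded and vanishes on $\p K$. Its vorticity is square integrable, because $\int_0^{a_2}ds/A\le\lambda+\La$. Estimate \eqref{decay} follows from Lemma \ref{lem:wake} and from Lemma \ref{lem:outer} with $\eta=\frac12$.

Write $\mathcal N(\bar\psi)=\p_s\bar f$, with $\bar f$ supported in a layer. We must estimate $\int\bar f\theta_s$, where $\theta$ is the stream function of the test field $\bv$. We use the logarithmic Hardy inequality
\begin{equation}\label{logH}
\int_{|\bx|\sim R_1}\frac{|\bv|^2}{\iota+\rho^2}\le C\log^2(R_1/\iota)\,\|\nabla\bv\|^2_{L^2},\qquad 0<\iota\le1,\quad R_1\ge2 .
\end{equation}
Outside the core, \eqref{split} gives $|\bar f|\le\La\omega/(RX)$ for $x\le X$. For $x\ge X$, Lemma \ref{lem:wake} gives $|\bar f|\le\nu^{-C}X^{-7/4}$. Hence $\|(1+\rho)\bar f\|_{L^2}\le\nu^{-C}X^{-1/4}\le\nu^{N+1}$ there.

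In the core, $|\bar f|\le\nu^{-C}|\log s|^C+\nn/\tA$. Also $\|\theta_s(\cdot,s)\|_{L^2_x}\le\La|\log s|^{1/2}\|\nabla\bv\|_{L^2}$. So the core contributes a negligible amount.
\end{proof}

\section{A-priori Bounds for the Remainder}\label{sec:lin}

\subsection{The good unknown and its norm}

Let $d=\nu^{\eta_0}$ and $X_1=\nu^{-C_1'}$. The small constant $\eta_0$ and the constant $C_1'\ge10$ are fixed in Section \ref{sec:NL}, independently of $N$. Define
\[
\mathcal Q=\{-3\le x\le2X_1,\ s\le2dR^2\},\qquad \mathcal Q^+=\{-4\le x\le4X_1,\ s\le4dR^2\}.
\]
The linearized operator is
\[
\mathcal L\phi=\{\bar\psi,kE\phi\}+\{\phi,\bar\zeta\}-\nu E(2akE\phi),\qquad \bar\zeta=kE\bar\psi .
\]
We divide by a slightly shifted velocity, so that the quotient is a legitimate test function. Put
\[
\kappa=1/X_1,\qquad u=\bar u+\kappa U,\qquad q=\phi/u,\qquad w=q_s,\qquad Z=u^{-1}\{\bar\psi+\kappa y,\,\cdot\,\},\qquad \hat m=uZu+p' .
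\]
By Proposition \ref{prop:bg}, $\kappa/2\le u\le2$. On $s\ge2\sqrt{a_1}$ we have $u\sim u^0+\kappa$ and $u\in uS$. Outside the core, $Z-\p_x$ equals $\p_s$ times a function in $sR^{-1}S$, and $\hat m-\bar m\in\nu^{1/4}R^{-1}S$.

Let $W=R^{-2}$. Integrals are now taken in $dx\,ds$. We define $\|q\|^2=\mathsf H_\parallel+\mathsf H_\perp+\mathsf D$, where
\[
\mathsf H_\parallel=\int\frac WRu^2w^2,\qquad \mathsf H_\perp=\int\frac WR\frac{u^2q_x^2}{2A},\qquad \mathsf D=\nu\int Wu\Big(2Aq_{ss}^2+2q_{xs}^2+\frac{q_{xx}^2}{2A}\Big).
\]
We also use
\[
\mathsf N_\parallel^2=\int\frac WR\Big(w^2+\frac{q^2}{s^2}\Big),\qquad \mathsf N_\perp^2=\int\frac WR\frac{q_x^2}A .
\]
Let $\mathcal V$ be the closure, in the norm $\|\nabla\bv\|_{L^2}$, of the stream functions of solenoidal fields in $C_c^\infty(\mathbb R^3\setminus K)$.

\begin{proposition}\label{prop:coer}
Let $\phi\in\mathcal V$ be supported in $\mathcal Q$. Let $\mathsf F$ be the supremum of $|\langle\mathcal L\phi,W\vartheta\rangle|$ over all $\vartheta\in\mathcal V$ supported in $\mathcal Q^+$ with $\|\vartheta\|\le1$. Then $\|q\|\le\La\mathsf F$.
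\end{proposition}

\subsection{Hardy-type inequalities}

\begin{lemma}\label{lem:hardy}
For $\nu\le\sigma\le1$,
\begin{gather}
\nu\int_{s\ge a_2}W\frac u{s^2}\Big(Aw^2+\frac{Aq^2}{s^2}+q_x^2\Big)\le\La\|q\|^2,\label{Ha}\\
\int_{s\le\sigma\psi_*}\frac WR\Big(w^2+\frac{q^2}{s^2}+\frac{q_x^2}A\Big)\le\La\sigma\|q\|^2.\label{Hb}
\end{gather}
Consequently $\mathsf N_\parallel+\mathsf N_\perp\le\La\|q\|$ and $\mathsf N_\perp^2\le\La(\sigma\|q\|^2+\sigma^{-2}\mathsf H_\perp)$. In the core,
\begin{equation}\label{Hc}
w^2+\frac{q^2}{s^2}+\frac{q_x^2}s\le|\log s|\,n(x),\qquad \int n\,dx+\int_{s\le a_2}A(E\phi)^2\le\nu^{-C}\|q\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first bound in \eqref{Hc} follows from $u\ge\kappa/2$ and the Cauchy--Schwarz inequality. On the body we may replace $|\log s|$ by $\lambda+\La$. Together with Proposition \ref{prop:bg}(3), this gives the bound on $E\phi$.

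Since $u^0/s$ is decreasing up to a constant factor, $\int_0^sds/u\le\La s/u$ for $s\ge a_2$. Hence $q_x^2\le\La(s/u)\int uq_{xs}^2ds$. This gives the $q_x$ terms, if we note that $s/(uA)\le\La\nu R/\psi_*$ for $a_2\le s\le\psi_*$.

As in \eqref{cell}, $w^2\le\La\psi_*^{-1}\int(R\nu Auw_s^2+u^2w^2)\,ds$ on $2\sqrt{a_1}\le s\le\psi_*$. This proves \eqref{Hb}. The consequences follow because $u\ge\sigma/\La$ for $s\ge\sigma\psi_*$.

It remains to treat the first two terms of \eqref{Ha}. Where $s\le a_0$, we use $w(x,0)=0$ and argue as for $q_x$. Where $s\ge a_0$, we have $\nu Au/s^2\le4\nu/s$. We then use the pointwise bound for $s\le\psi_*$, and $\nu/s\le1/R$ for $s\ge\psi_*$.
\end{proof}

The argument for \eqref{Hc} also shows that, for fixed $\nu$, division by $u$ is continuous on the elements of $\mathcal V$ supported in $\mathcal Q$. We may therefore assume that $\phi$ is smooth and vanishes near $K$.

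\subsection{The first multiplier}

For $\psi=\bar\psi+\kappa y$ and any function $g$, we have
\[
\{\phi,g\}=-\{\psi,qg_s\}+\p_s(q\{\psi,g\}).
\]
Take $g=u_s$, and note that $\{\psi,u_s\}=\hat m_s$. For any test function $\theta$ we obtain $-\langle\mathcal L\phi,\theta\rangle=J_1+\dots+J_5$, where
\begin{gather*}
J_1=\int k(u^2w)_sZ\theta,\qquad J_2=\int kuE'\phi\,Z\theta,\qquad J_3=\int\hat m_sq\theta_s,\qquad J_4=2\nu\int akE\phi\,E\theta,\\
J_5=\int(k-1)uu_{ss}qZ\theta+\int(\bar\zeta-u_s)\{\phi,\theta\}-\kappa\int kE\phi\,\{y,\theta\}.
\end{gather*}

\begin{lemma}\label{lem:first}
$\mathsf H_\parallel+\mathsf D\le2\mathsf F\|q\|+\La\|q\|(\mathsf N_\perp+\sqrt d\,\|q\|)$.
\end{lemma}

\begin{proof}
Take $\theta=Wq$. We write $\approx$ for equality up to $\La\|q\|(\mathsf N_\perp+\sqrt d\,\|q\|)$, and use $s\le4dR^2$ throughout. We estimate the error terms outside the core. Inside it, each of them has an extra factor $s$, or a factor which is negligible in $L^2$ by \eqref{Hc}. The exceptions are the terms containing $u_s$ or $\bar m$ whose sign we use, and these are covered by Proposition \ref{prop:bg}(3).

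\emph{Step 1: Transport terms.} We have $\p_sZ=Z\p_s-(Zu/u)\p_s$, and $uZ$ is skew-adjoint. Since $k-1\in sR^{-2}S$,
\[
J_1\approx-\int u^2w\,\p_sZ\theta=\mathsf H_\parallel+\tfrac32\int W(\hat m-p')w^2 .
\]
In $J_2$, move $\bar\p$ onto $kuZ\theta$. Second derivatives of $q$ then occur only in the forms $\bar\p q\,Z\bar\p q$ and $q\,Z\bar\p q$, and we integrate $Z$ by parts. This gives $|J_2|\le\La(\mathsf N_\perp^2+d\,\mathsf N_\parallel^2)$.

Since $\bar\zeta-u_s\in R^{-2}S$, the first two terms of $J_5$ are at most $\La\mathsf N_\parallel(\mathsf N_\perp+\sqrt d\,\mathsf N_\parallel)$. By \eqref{Ha}, the third is at most $\La\kappa(X_1/\nu)^{1/2}\|q\|^2$. Hence $J_2\approx0$ and $J_5\approx0$.

\emph{Step 2: Diffusive terms.} We have $E'\phi=u(q_{xx}/2A+r_1)$ and $E'\theta=W(q_{xx}/2A+r_2)$, where $\nu\int WAu\,r_i^2\le\La d\,\|q\|^2$. By \eqref{Ha} and Lemma \ref{lem:geo}(2),
\[
J_4\approx2\nu\int WA\phi_{ss}w_s+\nu\int W\big(2(uw)_s+u_{ss}q\big)q_{xx}+\nu\int W\frac{uq_{xx}^2}{2A}.
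\]
After integration by parts, the middle term is $\nu\int W(2uq_{xs}^2-u_{ss}q_x^2)+O(\La\sqrt\nu\|q\|^2)$. Since $u^0_s\ge-\nn$,
\[
2\nu Au_{ss}=\bar m-2\nu u_s\le\La/R+\La\nu^{5/4}/(s+b).
\]
So the negative part of $-\nu\int Wu_{ss}q_x^2$ is at most $\La\mathsf N_\perp^2+\La\nu^{1/4}\|q\|^2$.

\emph{Step 3: The damping term.} Define $\dot T$, $\tilde w$ and $\Pi$ as in Section \ref{sec:layer}, using the present $u$ and using $A$ in place of $\tA$. Then $2\nu A\phi_{ss}=\nu\dot T+\bar mq$. We may replace $\hat m$ by $\bar m$ in $J_1$ and $J_3$, at the cost of $\La\nu^{1/4}\mathsf N_\parallel^2$. Since $\int(\bar mqw_s+\bar m_sqw)\,ds=-\int\bar mw^2ds$, identity \eqref{square} gives
\[
J_1+J_3+2\nu\int WA\phi_{ss}w_s\approx\mathsf H_\parallel+2\nu\int WAuw_s^2+\int W\Pi .
\]
There are no boundary terms, because $w=0$ on the body and $Au_s=0$ on the axis.

By Proposition \ref{prop:bg} and \eqref{Ha},
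\[
\int W\Pi\ge-\int_{s\ge a_2}W\big(\tfrac12\Gamma^0\tilde w^2+\tfrac32p'w^2\big)-\La\nu^{1/4}\|q\|^2 .
\]
The integrand is nonpositive for $x\ge x_1$. For $x\le x_1$ the proof of Lemma \ref{lem:pos} applies, since $\tA\le2A$ and $u^0\le2u$ outside the core. It bounds the integral by $C\eps^{1/2}(\mathsf H_\parallel+\mathsf D)$, which we absorb.
\end{proof}

\subsection{The second multiplier}

\begin{lemma}\label{lem:second}
Let $\sigma$ be any negative power of $|\log\nu|$. For small $\nu$ we have $\mathsf H_\perp\le\La\sqrt\sigma\,\|q\|^2+\mathsf F\|q\|$, with $\La$ independent of $\sigma$.
\end{lemma}

\begin{proof}
Let $\mathsf H(\cdot,\cdot)$ be the bilinear form of $\mathsf H_\parallel+\mathsf H_\perp$. Put $g=(1-\chi(s/\sigma\psi_*))q$. By Lemma \ref{lem:hardy}, $\mathsf H(q-g)\le\La\sigma\|q\|^2$ and $\|g\|\le\La\|q\|$.

For $|t|\le t_0:=d^{1/4}$, let $g_t$ be the composition of $g$ with the time $t$ flow of $RZ$. It is supported in $\mathcal Q^+$, outside the core. By the bounds on $Z$ and Lemma \ref{lem:hardy}, $\|g_t\|\le\La\|q\|$. The composition preserves $\mathsf H$ up to a relative error $\La|t|$. Set
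\[
\vartheta=\int_0^t(g_{-t'}-g_{t'})\,dt',\qquad\text{so that}\qquad RZ\vartheta=2g-g_t-g_{-t},\qquad \|\vartheta\|\le\La t_0\|q\| .
\]
Take $\theta=W\vartheta$. By Lemma \ref{lem:hardy}, $J_3$, $J_4$ and $J_5$ are at most $\La\|q\|\|\vartheta\|$. One integration by parts gives
\[
J_1+J_2=-\mathsf H(q,\,2g-g_t-g_{-t})+O\big(\La(t_0+\sqrt d)\|q\|^2\big).
\]
Replacing $q$ by $g$ in the first slot costs $\La\sqrt\sigma\|q\|^2$. By the approximate invariance of $\mathsf H$, the form then equals $\mathsf H(g-g_t)+O(\La t_0\|q\|^2)$. Therefore
\[
\mathsf H(g-g_t)\le\La\sqrt\sigma\|q\|^2+\La t_0\mathsf F\|q\| .
\]
The same bound holds for $g-\bar g$, where $\bar g$ is the average of $g_t$ over $[0,t_0]$.

Finally, $RZ\bar g=(g_{t_0}-g)/t_0$, and $g^2/(AR^2)\le4d\,(g/s)^2$. Hence $\mathsf H_\perp(\bar g)\le\La d\,t_0^{-2}\|q\|^2=\La\sqrt d\,\|q\|^2$. We conclude by writing $q=(q-g)+(g-\bar g)+\bar g$.
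\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coer}]
Combine Lemma \ref{lem:second} with Lemma \ref{lem:hardy}, the latter used with $\sigma^{1/6}$. This gives $\mathsf N_\perp^2\le\La\sigma^{1/6}\|q\|^2+\La\sigma^{-1/3}\mathsf F\|q\|$. Insert this in Lemma \ref{lem:first}, and take for $\sigma$ a sufficiently large negative power of $|\log\nu|$.
\end{proof}

\section{Nonlinear Analysis}\label{sec:NL}

Let $\Omega$ be a very large ball with $K$ removed. For $0\le t\le1$ we consider solutions of
\begin{equation}\label{homot}
\mathcal L\phi+t\{\phi,\zeta\}=-t\mathcal N(\bar\psi),\qquad \zeta=kE\phi,
\end{equation}
whose velocity $\bv$ lies in the $H^1$ closure of the solenoidal fields in $C_c^\infty(\Omega)$. Let $\chi_{\mathcal Q}$ be a cut-off adapted to $\mathcal Q$, equal to $1$ on $\{-2\le x\le X_1,\ s\le dR^2\}$. Put
\[
\mathsf M=\|\nabla\bv\|_{L^2},\qquad \mathsf Q=\|\chi_{\mathcal Q}\phi/u\|,
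\]
and assume that $\mathsf M\le\nu^{N/2}$.

\subsection{The remainder outside the layer}

\begin{lemma}\label{lem:vort}
In $|\bx|\le X_1^{50}$, outside a tube $\mathcal T=\{x\ge-1,\ s\le\La\sqrt\nu R\}$, we have $|\zeta|\le X_1^{-20}\mathsf M$.
\end{lemma}

\begin{proof}
Consider the points at distance at least $\nu$ from the layer which carries $\bar\zeta$. There
\[
(\bar\bu+t\bv)\cdot\nabla\zeta=\nu\Delta_5\zeta,\qquad \bar\bu\cdot e\ge\tfrac12 .
\]
Interior estimates at scale $\nu$ give $|\bv|+|\zeta|\le\nu^{-3}\mathsf M$. Some shell of unit thickness between the radii $X_1^{50}$ and $2X_1^{50}$ carries a Dirichlet integral at most $CX_1^{-50}\mathsf M^2$. On its middle sphere, $|\zeta|\le X_1^{-21}\mathsf M$ at these points. We apply the maximum principle twice inside this sphere.

First, $e^{(z+1/2)/\sqrt\nu}$ is a supersolution. This proves the bound $2X_1^{-21}\mathsf M$ for $z\le-\frac34$.

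Second, let $n=\log^2\nu$, let $\La_1$ be large, and put $B=(\La_1\sqrt\nu(z+5)/\bar\psi)^n$ on $\{z\ge-2,\ B\le1\}$. Since $\bar\bu\cdot\nabla\bar\psi=0$ and $N$ is large, the transport term is at least $nB/(4(z+5))$. The diffusion term is at most
\[
C\nu n^2B\big(\rho^2\bar\psi^{-2}+\bar\psi^{-1}+(z+5)^{-2}\big),
\]
which is smaller. So $B$ is a supersolution. It is negligible where $\bar\psi\ge3\La_1\sqrt\nu(z+5)$.
\end{proof}

\begin{lemma}\label{lem:harm}
In $|\bx|\le8X_1$, outside $\{x\ge-\frac74,\ s\le\frac12dR^2\}$, we have
\[
|\phi/a|\le\La d^{-C}(\nu^{1/4}\mathsf Q+\mathsf M/X_1),
\]
where the exponent $C$ is absolute.
\end{lemma}

\begin{proof}
We solve $\Delta_5(\phi/a)=2\zeta$ with the Dirichlet Green function $\mathcal G$ of a ball in $\mathbb R^5$, of radius about $X_1^2$, with the body removed. Since $\|\phi/a\|_{L^6(\mathbb R^3)}\le C\mathsf M$, we can choose the radius so that the boundary values contribute at most $C\mathsf M/X_1$. The vorticity outside $\mathcal T$ contributes less, by Lemma \ref{lem:vort}.

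Split the rest with cut-offs $\chi_j$ adapted to the dyadic pieces $\mathcal T_j$ of $\mathcal T$, on which $R\sim R_j$. On $\mathcal T_j$,
\[
0\le\mathcal G\le Cd^{-C}R_j^{-3}\,y/a .
\]
Away from the body, this is the free space bound. Near the body it follows by comparison with the harmonic function $y/a$ in $\{-\frac32\le x\le3,\ s\le d/4\}$.

The pieces with $R_j\ge X_1/4$ have volume at most $R_j^3$ in $\mathbb R^5$. By the Cauchy--Schwarz inequality, they contribute at most $d^{-C}X_1^{-3/2}\mathsf M$.

Each remaining piece contributes a multiple of $\int a\mathcal G\chi_jE\phi$. Since $E(a\mathcal G)=0$ there, Caccioppoli's identity bounds the kinetic energy of $a\mathcal G\chi_j$ by $\La d^{-C}R_j^{-6}\sqrt\nu R_j^2$. By Lemma \ref{lem:hardy}, $\|\bv\|_{L^2(\mathcal T_j)}\le\La R_j^{3/2}\mathsf Q$. The contribution is therefore at most $\La d^{-C}\nu^{1/4}R_j^{-1/2}\mathsf Q$, and we sum over $j$.
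\end{proof}

\subsection{Closing the estimates}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
\emph{Step 1: The energy estimate.} Testing \eqref{homot} with $\phi$ gives
\[
\nu\mathsf M\le\big\|\,|\bar\bu-e|\,|\bv|\,\big\|_{L^2}+\nu^N .
\]
Let $X_0=\nu^{-5C_0-10}$. By \eqref{decay} and \eqref{logH}, the part of the norm in $|\bx|\ge X_0$ is at most $\nu\mathsf M/2$. In $|\bx|\le X_0$ we use Lemma \ref{lem:hardy} where $\chi_{\mathcal Q}=1$. Elsewhere we use Lemmas \ref{lem:vort} and \ref{lem:harm} and interior estimates. This gives
\begin{equation}\label{Mest}
\mathsf M\le\nu^{-C_1}(\mathsf Q+\mathsf M/X_1+\nu^N),
\end{equation}
where $C_1\ge5C_0$ does not depend on $X_1$ or $N$. We now fix $X_1=\nu^{-2C_1-20}$.

\emph{Step 2: The localized estimate.} We apply Proposition \ref{prop:coer} to $\chi_{\mathcal Q}\phi$. Let $\|\vartheta\|\le1$ and $\theta=W\vartheta$. By \eqref{homot} and Sobolev's inequality,
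\[
|\langle\mathcal L\phi,\chi_{\mathcal Q}\theta\rangle|\le\nu^{-C}(\nu^N+\mathsf M^2).
\]
The difference between this pairing and $\langle\mathcal L(\chi_{\mathcal Q}\phi),\theta\rangle$ is an integral over the support of $\nabla\chi_{\mathcal Q}$. For a field $\bv$ and a test field $\boldsymbol\xi$, the weak form of $\mathcal L$ has an integrand bounded by
\[
C|\nabla\bv|\,(|\boldsymbol\xi|+\nu|\nabla\boldsymbol\xi|)+C|\operatorname{curl}\bar\bu|\,|\bv|\,|\boldsymbol\xi| .
\]
On a dyadic piece $R\sim R_j$ of this support we have $u\sim1$. Hence the fields of $\theta$ and $\chi_{\mathcal Q}\theta$ satisfy $\|\boldsymbol\xi\|_{L^2}+\nu\|\nabla\boldsymbol\xi\|_{L^2}\le\La d^{-C}R_j^{-1/2}$.

On the lateral and upstream parts, $\operatorname{curl}\bar\bu=0$. There Lemmas \ref{lem:vort} and \ref{lem:harm}, with interior estimates, bound the gradients of the fields of $\phi$ and $\chi_{\mathcal Q}\phi$ in $L^2$ by $\La d^{-C}R_j^{1/2}(\nu^{1/4}\mathsf Q+\mathsf M/X_1)$.

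On the downstream part, $R_j\sim X_1$. There these gradients are at most $Cd^{-C}\mathsf M$ in $L^2$, by Hardy's inequality. The curl term is handled by \eqref{logH}, since $|\operatorname{curl}\bar\bu|^2\le\La/(a_1+\rho^2)$.

Fix $\eta_0$ so that all these factors $d^{-C}$ are at most $\nu^{-1/8}$. Then
\[
\mathsf Q\le\La\nu^{1/8}\mathsf Q+\nu^{-1}X_1^{-1/2}\mathsf M+\nu^{-C}(\nu^N+\mathsf M^2).
\]
Together with \eqref{Mest}, this gives $\mathsf M\le\nu^{-C_2}(\nu^N+\mathsf M^2)$, with $C_2$ independent of $N$.

\emph{Step 3: Existence.} If $N>2C_2$, no solution of \eqref{homot} has $\mathsf M=\nu^{N/2}$. On $\Omega$, equation \eqref{homot} is a compact perturbation of the Stokes system. At $t=0$ it is linear, and we have just shown that its kernel is trivial. So its Leray--Schauder degree is $\pm1$, and there is a solution at $t=1$ with $\mathsf M<\nu^{N/2}$. We let the radius of $\Omega$ tend to infinity and take a weak limit.
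\end{proof}

\subsection{Proof of Theorem \ref{main}}

\emph{Parts (1) and (2).} In $\{\rho\ge\nu^2/2\}$, the wall has bounded geometry at scale $\nu^3$. The residual force there is $O(\nu^N)$ in $L^4$ on each ball of that size. Local estimates for the Stokes system, up to the boundary, give
\[
|\bv|+|\nabla\bv|\le\nu^{N/2-C}\qquad\text{for }\rho\ge\nu^2,\qquad\text{where }\bv=\bu^\nu-\bar\bu .
\]
The pointwise bound in (1) now follows from \eqref{close} and Lemmas \ref{lem:outer} and \ref{lem:wake}, since the transverse velocity of $\bar\bu$ is at most $\La\sqrt\delta/R$. The $L^2$ bound follows because the layer has volume at most $C_B\La\sqrt\nu$ in $B$.

Where $a_0\ge\nu^5$, Lemma \ref{lem:bar} and \eqref{close} give $\bar u_s(x,0)\ge1/(\La b)$. We use the bound on $\bar m$ for $s\le\nu^7$, and Proposition \ref{prop:bg}(1) for larger $s$. This gives $\bar u\ge\nu\min(s,1)$ throughout $\{\rho\ge\nu^2\}$. Since $\bv$ vanishes on the wall, (2) follows.

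\emph{Part (3).} We have $F^\nu=\nu\int|\operatorname{curl}\bu^\nu|^2$. The remainder $\bv$, the corrections \eqref{close} and the core each have dissipation at most $\La\nu$. So does the Robin term $\nu\int\gamma\,u^0(x,0)^2dx$. Multiplying \eqref{vM} by $u$ gives
\begin{equation}\label{diss}
\frac d{dx}\int\tfrac12(U^2-u^2)\,d\psi=2\nu\int\tA u_s^2\,ds+\nu\gamma u(x,0)^2 .
\end{equation}
At $x=X$ we have $u^0=1+o(1)$. By \eqref{thick}, the pressure term in \eqref{mom} is at most $C|p'|\hat\psi+\nn$. Hence, for small $\nu$,
\begin{equation}\label{Fmom}
F^\nu=2\pi\int(U-u^0)(2,\psi)\,d\psi+O(\eps^{9/10}\sqrt{\eps\nu}),
\end{equation}
with a constant independent of $\eps$.

Take any sequence $\eps\to0$, and let $\nu\to0$ sufficiently fast. Set $\psi=\sqrt{\eps\nu}\,\eta$. Then \eqref{vM} becomes
\[
u_x+p'/u=\p_\eta\big(\eps^{-1}\tA\,(u^2)_\eta\big),\qquad \eps^{-1}\tA\to e^{-1/g(x)}\ \text{ locally uniformly}.
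\]
The solutions increase in $\eta$. By \eqref{thick} they satisfy $u^2\ge c\min(1,\eta)$ and $U^2-u^2\le Ce^{-c\eta}+\nn$. They are therefore precompact in $C_xL^1_{\eta,\mathrm{loc}}$, with uniformly small tails. By \eqref{diss}, $\iint e^{-1/g}uu_\eta^2$ is bounded. By Lemma \ref{lem:bar}, $u(x,0)\to0$ for $0<x<1$, and $u\to1$ for $x\le0$.

In Mangler's variable $\tau=2\int_0^xe^{-1/g}$, every limit is thus a finite energy weak solution of
\[
u_\tau=\tfrac12(u^2)_{\eta\eta},\qquad u|_{\eta=0}=0,\qquad u|_{\tau=0}=1 .
\]
Such a solution is unique, by Oleinik's argument: test the difference of two solutions with $\int_\tau^{\tau_1}(u_1^2-u_2^2)\,d\tau'$. The limit is therefore the Blasius solution, for which $\int(1-u)\,d\eta=2f_B''(0)\sqrt\tau$. Since $\eps\tau(2)=(1+o(1))\int_0^1r^2dz$, formula \eqref{Fmom} yields \eqref{drag}. \qed

\end{document}
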